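# The Complexity of Holant Problems over Finite Domains with Real Weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a complexity dichotomy for Holant problems with algebraic real weights on every finite domain. The functions need not be symmetric, and no auxiliary functions are assumed. The theorem also covers complex-valued function sets that are closed under conjugation.

The criterion is a single condition, which we call the Triangle condition. It asks that every realizable tensor, with its inputs divided into three parts, be an orthogonal sum of tensors that join the parts only in pairs. If $\mathcal F$ satisfies the condition, then $\mathrm{Holant}(\mathcal F)$ is computable in polynomial time. Otherwise it is #P-hard. The condition is decidable.

## 1 Introduction

Many counting problems ask for a sum of products of local weights. The basic question about a family of such problems is whether each member is either in FP or #P-hard. For graph homomorphisms and counting constraint satisfaction problems (#CSP), this is known on every finite domain [BG, Bu, DR, CCL, CC].

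Holant problems [CLX1] form a larger family. Fix a set $\mathcal F$ of functions on the domain $[q]$. An instance of $\mathrm{Holant}(\mathcal F)$ is a multigraph in which each vertex $v$ applies a function $f_v\in\mathcal F$ to an ordered list $E(v)$ of its edges. The output is
$$\sum_{\sigma:E\to[q]}\ \prod_v f_v(\sigma|_{E(v)}).$$
The framework #CSP is the case in which all equality functions are available.

The Boolean case $q=2$ is now complete. Lin and Wang [LW] classified non-negative functions, and Shao and Cai [SC] classified real functions. Guan, Shao and Tang [GST] treated sets closed under conjugation, and Liu, Meng and Wang [LMW] treated all complex sets.

Much less is known for $q\ge3$. Cai, Guo and Williams [CGW] classified a single ternary function invariant under permutations of the domain. The other dichotomies we know assume that the functions are symmetric and that all unary functions are available. For $q=3$ they cover one ternary function [CLX2], real sets [CI1] and complex sets [CI2]. For $q=4$ they cover one real ternary function [Li].

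We prove a decidable dichotomy for every $q$ and every finite set of algebraic functions closed under conjugation (Theorem 7.1). In particular, it covers all real weights. This extends the dichotomies of [LW, SC, GST] from the Boolean domain to all finite domains. To our knowledge it is new for every $q\geq3$, even for non-negative weights. Complex sets that are not closed under conjugation are outside its scope, so it does not contain [LMW] or [CI2]. The criterion is structural, like those for general #CSP, and is not a list of normal forms.

Lin and Wang organized their proof around the Block-rank-one condition. That condition is sufficient for tractability but not necessary, so they analyzed the exceptions separately. We replace it by a condition that does not depend on a basis. It is stated in terms of *sums of triangles*, a class of tensors introduced by Zou, Siva, Soejima, Mong and Zaletel [ZS] in the study of entanglement. The separation then has no exceptions:

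**I. $\mathcal F$ satisfies the Triangle condition.** Then $\mathrm{Holant}(\mathcal F)$ is in FP.

**II. $\mathcal F$ violates the condition.** Then $\mathrm{Holant}(\mathcal F)$ is #P-hard.

In Part II, a violation yields an arbitrarily weak interaction between two wires. Without unary functions we cannot pin these wires. Instead, we couple the instance to a family of probe networks and interpolate. This simulates a matrix that need not be realizable, and leads to a hard graph homomorphism problem.

In Part I, we use induction on the dimension carried by an edge. An edge of largest dimension can be split, conditioned on a variable, bundled with another edge, or contracted along a path. The variables are summed by the method of Cai and Chen [CC].

Section 2 contains preliminaries, and Section 3 characterizes sums of triangles. Section 4 shows that the condition survives several decompositions. Sections 5 and 6 prove Parts II and I. Section 7 states the dichotomy and proves decidability. Section 8 returns to non-negative weights.

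## 2 Preliminaries

### 2.1 Tensors and Sorts

All numbers are algebraic, apart from continuous parameters inside proofs. A *sort* is a finite-dimensional Hilbert space $W$ with a fixed orthonormal basis. Each leg of a tensor has a sort, and an edge contracts a $W$-leg with a leg of the conjugate sort $\overline W$. A function on $[q]^n$ is a tensor with $n$ legs of sort $V=\mathbb C^q$, and we identify $V$ with $\overline V$. The space $\mathrm{End}(W)=W\otimes\overline W$ carries the trace inner product.

We write $\Pi_U$ for the orthogonal projection onto a subspace $U$. If $M$ is positive semidefinite (PSD), then $M^s$ raises the positive eigenvalues to the power $s$ and vanishes on the kernel. Thus $(TT^*)^0$ is the projection onto the column space of $T$.

Let $A$ be a set of legs of $\psi$. We also write $A$ for the tensor product of their sorts. The *marginal* $\rho_A$ is the partial trace of $\psi\psi^*$ over the other legs. Its range is the *support of $\psi$ on $A$*. A leg is *full* if the support on it is its whole sort. The *slices* on $A$ of an operator $K$ on $A\otimes B$ are the matrices $\mathrm{tr}_B(K(I\otimes Y))$ with $Y\in\mathrm{End}(B)$. Operators are extended by the identity on factors they do not mention.

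We use the following standard facts.

- A unital $*$-algebra $\mathcal N$ of matrices has the form $\bigoplus_\alpha I_{A'_\alpha}\otimes\mathrm{End}(A''_\alpha)$ for an orthogonal decomposition of the space. It is spanned by its unitaries, and also by its projections.
- Two vectors with the same marginal on one factor differ by an isometry between their supports on the other factor.
- A map $X\mapsto\sum_jL_jXL_j^*$ is called completely positive. Regrouping its four legs gives its *Choi matrix*, which is PSD with column space $\mathrm{span}\{L_j\}$. Every map with a PSD Choi matrix has this form. The Choi matrix of $\Pi_{\mathcal N}$ has the commutant $\mathcal N'$ as its column space.

### 2.2 Realizability

A *gate* over a set $\mathcal G$ is a network with dangling edges whose vertices carry tensors of $\mathcal G$ or their conjugates. Bare edges are allowed. Scalar multiples of the resulting tensors are called *realizable*. Marginals, adjoints and matrix products of realizable tensors are realizable.

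Throughout, $\mathcal F$ is a finite set of functions on $[q]$ that is closed under conjugation. Adding a realizable tensor to $\mathcal F$ does not make the problem harder. If $\Pi_U$ is realizable, then networks having $U$ as an extra sort can be simulated by inserting $\Pi_U$ on the corresponding edges.

### 2.3 Two Results on Counting CSP

**Theorem 2.1** ([BG]; see also [CCL]). *Let $B$ be a symmetric matrix with non-negative algebraic entries. Suppose that $B_{aa},B_{ab},B_{bb}>0$ and $B_{aa}B_{bb}\ne B_{ab}^2$ for some $a,b$. Then computing $\sum_\sigma\prod_{uv\in E}B_{\sigma(u)\sigma(v)}$ for an input graph is #P-hard.*

A *Mal'tsev operation* on a finite set $D$ is a map $\mathsf m:D^3\to D$ with $\mathsf m(a,a,b)=\mathsf m(b,a,a)=b$. A relation $R\subseteq D^n$ is *invariant* if it is closed under $\mathsf m$ applied coordinatewise. A *fork* of $R$ is a triple $(i,a,b)$, possibly with $a=b$, such that two tuples of $R$ agree before position $i$ and have the values $a,b$ at position $i$. A *frame* is a subset of $O(n)$ tuples with the same forks as $R$.

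**Theorem 2.2** ([BD]; see also [DR]). *Fix $(D,\mathsf m)$. A frame of an invariant relation $R$ generates $R$ under $\mathsf m$. Given a frame of $R$ and an invariant constraint on boundedly many coordinates, a frame of their intersection is computable in polynomial time.*

Singletons are invariant, so membership in $R$ can be tested in polynomial time. Deleting the last coordinate of a frame gives a frame of the projection.

### 2.4 Interpolation

**Lemma 2.3.** *Let $g_1,\dots,g_s\in\mathcal G$ be square matrices on the same space, and let $\gamma$ lie in the Zariski closure of the semigroup they generate. Then $\mathrm{Holant}(\mathcal G\cup\{\gamma\})\le_{\mathsf T}\mathrm{Holant}(\mathcal G)$.*

*Proof.* Suppose $\gamma$ occurs $m$ times. The value is a linear function of the vector $v(\gamma)$ of all monomials of degree $m$ in the entries of $\gamma$. This vector has polynomial length.

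Multiplying a word $w$ by $g_i$ acts linearly on $v(w)$. Hence the spans of the vectors $v(w)$, over words of increasing length, grow strictly until they stabilize. A basis consisting of words of polynomial length can therefore be found in polynomial time. The final span contains $v(\gamma)$, because a linear form vanishing on it is a polynomial vanishing on the semigroup. Query the basis words and take the corresponding linear combination. ∎

We use three kinds of Zariski closure.

1. If $M$ is PSD, the closure of $\{M^k:k\ge1\}$ contains $M^s$ for all real $s$. Indeed, a sum $\sum_\mu c_\mu\mu^s$ with $\mu>0$ that vanishes at all positive integers vanishes identically. The closure also contains $\lim_k M^k$ when this limit exists.
2. The closure of a semigroup of invertible matrices contains the closure of the group it generates.
3. Every $\theta\in\mathbb R^p$ is a limit of rational vectors $\theta'$ satisfying all homogeneous integer linear relations of $\theta$. We call these *rational approximations*. The point $(2^{\theta'_a})_a$ lies in the closure of $\{(e^{s\theta_a})_a:s\in\mathbb R\}$, since monomials that agree on this curve also agree at the point.

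## 3 Sums of Triangles

**Definition 3.1** ([ZS]). A tensor in $A\otimes B\otimes C$ is a *triangle* if there are factorizations of Hilbert spaces $A=A'\otimes A''$, $B=B'\otimes B''$, $C=C'\otimes C''$ under which it is a product of three vectors in
$$A''\otimes B',\qquad B''\otimes C',\qquad C''\otimes A'.$$
A *sum of triangles* is a sum of triangles $\psi_\alpha\in A_\alpha\otimes B_\alpha\otimes C_\alpha$, where the subspaces $A_\alpha$ are mutually orthogonal, and likewise the $B_\alpha$ and the $C_\alpha$.

For example, the ternary equality and the trace form $\mathrm{tr}(XYZ)$ are sums of triangles. The Boolean ternary Exact-One function is not.

**Definition 3.2 (Triangle condition).** A set of tensors satisfies the *Triangle condition* if every tensor realizable from it is a sum of triangles, for every partition of its legs into three possibly empty parts.

Let $\psi\ne0$, and replace $A,B,C$ by the supports of $\psi$. Put
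$$K_B=\rho_A^{-1/2}\rho_{AB}\,\rho_A^{-1/2},\qquad K_C=\rho_A^{-1/2}\rho_{AC}\,\rho_A^{-1/2},$$
$$T_1=\rho_A\,\rho_{AB}\,\rho_B,\qquad T_2=\rho_B\,\rho_{AB}\,\rho_{AC}\,\rho_C .$$
Let $\mathcal N_B$ and $\mathcal N_C$ be the spaces of slices of $K_B$ and $K_C$ on $A$. Then $K_B$ commutes with $K_C$ exactly when $\mathcal N_B$ and $\mathcal N_C$ commute elementwise.

For a sum of triangles we may take all the two-part vectors to have full rank. Then $\rho_A=\bigoplus_\alpha\sigma'_\alpha\otimes\sigma''_\alpha$ with invertible factors, and
$$\mathcal N_B=\bigoplus_\alpha I\otimes\mathrm{End}(A''_\alpha),\qquad \mathcal N_C=\bigoplus_\alpha\mathrm{End}(A'_\alpha)\otimes I.\tag{3.1}$$
The slices of $\rho_{AB}$ and $\rho_{AC}$ on $A$ form, respectively, the spaces
$$\bigoplus_\alpha\sigma'_\alpha\otimes\mathrm{End}(A''_\alpha),\qquad\bigoplus_\alpha\mathrm{End}(A'_\alpha)\otimes\sigma''_\alpha.\tag{3.2}$$

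**Lemma 3.3.** *The following are equivalent.*

*(a) $\psi$ is a sum of triangles.*

*(b) $K_BK_C=K_CK_B$ for every ordering of the three parts.*

*(c) $T_1$ and $T_2$ are Hermitian for every ordering of the three parts.*

The argument for (b)⇒(a) is related to complementary recovery in quantum error correction [Ha].

*Proof.* (a)⇒(c). Both $T_j$ are additive over the summands and multiplicative under tensor products. So we may assume that $\psi$ lies in two of the parts. Put $v=\rho_A\psi$.

- If $\psi\in A\otimes B$, then $v=\rho_B\psi$, and both $T_j$ are positive multiples of $vv^*$.
- If $\psi\in A\otimes C$, they are positive multiples of $\rho_A^2$ and $vv^*$.
- If $\psi\in B\otimes C$, they are positive multiples of $\rho_B^2$ and $\rho_B^2\rho_C^2$.

(c)⇒(b). The equation $T_1=T_1^*$ says that $\rho_{AB}$ commutes with $\rho_A^{-1}\rho_B$. Hence so does $K_B$. Likewise $K_C$ commutes with $\rho_A^{-1}\rho_C$. Both therefore commute with $G=\rho_A^{-1}\rho_B\rho_C$, and
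$$T_2=\rho_A^{1/2}\rho_BK_B\,\rho_A\,K_C\rho_C\rho_A^{1/2}=\rho_A^{3/2}K_B\,G\,K_C\,\rho_A^{3/2}.$$
Since $T_2$ is Hermitian and $G$ is invertible, $K_B$ and $K_C$ commute.

(b)⇒(a). Let $\varphi=\rho_A^{-1/2}\psi$ and $N=\{X\in\mathrm{End}(A):X\varphi\in\mathrm{End}(B)\varphi\}$. If $X\varphi=Y\varphi$, then $X=\mathrm{tr}_{BC}(Y\varphi\varphi^*)$, so $N\subseteq\mathcal N_B$.

A unitary $X\in\mathcal N_C'$ commutes with $K_C$. Thus $X\varphi$ and $\varphi$ have the same marginal on $AC$, and $X\varphi=Y\varphi$ for a unitary $Y$ on $B$. By (b),
$$\mathcal N_C'\subseteq N\subseteq\mathcal N_B\subseteq\mathcal N_C',$$
so these spaces coincide.

Now define
$$N_A=\{X:X\psi\in\mathrm{End}(B)\psi\},\qquad N_B=\{Y:Y\psi\in\mathrm{End}(A)\psi\}.$$
The equation $X\psi=Y\psi$ defines an anti-isomorphism between these algebras. The algebra $N_B$ is spanned by the unitaries $Y$ found above, and it contains their inverses. So it is a $*$-algebra. Exchanging $A$ and $B$ shows the same for $N_A$.

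Write $N_A=\bigoplus I\otimes\mathrm{End}(A''_\alpha)$ and $N_B=\bigoplus\mathrm{End}(B'_\alpha)\otimes I$, with corresponding summands. On each summand the anti-isomorphism is given by $Xm_\alpha=Ym_\alpha$ for a full-rank vector $m_\alpha\in A''_\alpha\otimes B'_\alpha$. The only vectors satisfying all these equations are the multiples of $m_\alpha$. Therefore
$$\psi=\sum_\alpha m_\alpha\otimes\chi_\alpha,\qquad\chi_\alpha\in A'_\alpha\otimes B''_\alpha\otimes C.$$

Let $\sigma'_\alpha$ be the marginal of $\chi_\alpha$ on $A'_\alpha$. Since $N_A=\rho_A^{1/2}\mathcal N_B\,\rho_A^{-1/2}$, the slices of $\rho_{AB}$ form the space
$$N_A\rho_A=\bigoplus_\alpha\sigma'_\alpha\otimes\mathrm{End}(A''_\alpha).$$
It follows that $\mathrm{tr}_C(\chi_\alpha\chi_\beta^*)=0$ for $\alpha\neq\beta$, so the supports on $C$ are orthogonal. It also follows that $\mathrm{tr}_C(\chi_\alpha\chi_\alpha^*)=\sigma'_\alpha\otimes\tau_\alpha$ for some $\tau_\alpha$. Up to an isometry on $C$, the vector $\chi_\alpha$ is then a product of two vectors with marginals $\sigma'_\alpha$ and $\tau_\alpha$. ∎

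**Lemma 3.4.** *(i) If $\chi$ is a nonzero triangle and $\psi\otimes\chi$ is a sum of triangles, then $\psi$ is one.*

*(ii) If $\sum_z\psi(z)\otimes e_z\otimes e_z\otimes e_z$ is a sum of triangles, with one copy of $e_z$ in each part, then every $\psi(z)$ is one.*

*Proof.* Use criterion (b). In (i), the operators $K_B,K_C$ are tensor products. Those of $\chi$ commute, and their product is nonzero because its partial trace over $BC$ is $I$. In (ii), the operators are direct sums over $z$. ∎

**Lemma 3.5.** *Let $\psi(x)\in A\otimes C_0$. Suppose that $\sum_x\psi(x)\otimes e_x\otimes e_x$ is a sum of triangles, where $B$ is the first copy of $e_x$ and $C$ consists of $C_0$ and the second copy. Then the supports of the $\psi(x)$ on $A$ are pairwise equal or orthogonal.*

*Proof.* The marginal $\rho_A(x)$ of $\psi(x)$ is a slice of both $\rho_{AB}$ and $\rho_{AC}$. By (3.2), it equals $\sum_\alpha p_\alpha(x)\,\sigma'_\alpha\otimes\sigma''_\alpha$ for some $p_\alpha(x)\geq0$. The marginal of the $\alpha$-th triangle on $B$ is a positive multiple of $\sum_xp_\alpha(x)e_xe_x^*$. These marginals have orthogonal supports. Hence $p_\alpha(x)\ne0$ for at most one $\alpha$. ∎

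## 4 Decomposition

Let $W=\bigoplus_{\alpha\in D}W_\alpha$ be an orthogonal decomposition, with projections $P_\alpha$ of ranks $d_\alpha$. Put $\Delta=\mathrm{span}\{P_\alpha\}\subseteq\mathrm{End}(W)$, with orthonormal basis $e_\alpha=P_\alpha/\sqrt{d_\alpha}$. The next lemma turns $\alpha$ into a #CSP variable.

**Lemma 4.1.** *From $\Pi_\Delta$, gates and rational powers of PSD matrices produce all equalities $\sum_\alpha e_\alpha^{\otimes k}$ and the control tensor $\sum_\alpha e_\alpha\otimes P_\alpha$.*

*Proof.* Since $\overline{P_\alpha}=P_\alpha^{\mathsf T}$, exchanging two legs identifies $\overline\Delta$ with $\Delta$ and preserves the basis. Matrix multiplication is a gate made of bare edges. Its restriction to $\Delta$ is $\sum_\alpha d_\alpha^{-1/2}e_\alpha^{\otimes3}$.

A marginal of this tensor is $\mathrm{diag}(d_\alpha^{-1})$, so we obtain $\mathrm{diag}(d_\alpha^{1/2})$. Applying this matrix to one leg gives the ternary equality, and hence all equalities. Applying it to one side of $\Pi_\Delta$ gives the control tensor. ∎

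Lin and Wang showed how to extract tensor factors and how to add constants to a balanced set [LW]. We need analogous operations for the Triangle condition.

**Lemma 4.2.** *If $\mathcal F$ satisfies the Triangle condition, then it is contained in a set $\mathcal C$ that satisfies the condition, is closed under gates, and has the following properties.*

1. *If $M\in\mathcal C$ is PSD and $s\in\mathbb Q$, then $M^s\in\mathcal C$.*
2. *If $\Pi_U\in\mathcal C$, where $U$ is a subspace of a product of sorts, then $U$ with any orthonormal basis is a sort, and its inclusion map is in $\mathcal C$.*
3. *If $\phi\otimes\chi\in\mathcal C$ is nonzero, then $\phi\in\mathcal C$.*
4. *If all equalities on a sort are in $\mathcal C$, then so are its basis vectors.*
5. *If a sort factors as $W=W_1\otimes W_2$ and the projection onto $\mathrm{End}(W_1)\otimes I$ is in $\mathcal C$, then $W_1,W_2$ are sorts and the identification $W\to W_1\otimes W_2$ is in $\mathcal C$.*

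*Proof.* We show that each addition preserves the condition, using fresh sorts in items 2 and 5. Only countably many additions are ever possible, and each gate uses finitely many tensors. So we can perform them all in turn and take the union. In each case, let $\psi$ be a gate over the enlarged set, with a partition of its legs.

1. Regard $s$ as a real parameter. The entries of $T_j-T_j^*$ have the form $\sum_\mu c_\mu\mu^s$ with $\mu>0$. They vanish for positive integers $s$, hence for all $s$. Apply Lemma 3.3.

2. Replace each $U$-edge by $\Pi_U$, and embed each dangling $U$-leg. This gives an old gate that differs from $\psi$ by isometries on the legs.

3. Replace each $\phi$ by $\phi\otimes\chi$, and similarly for conjugates. Put all the new dangling legs in part $A$, and apply Lemma 3.4(i).

4. Replace every occurrence of a basis vector $e_\alpha$ by $e_{z_\alpha}$, obtaining $\psi(z)$. Equalities realize $\sum_z\psi(z)\otimes e_z^{\otimes3}$ over the old set. Apply Lemma 3.4(ii).

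5. Up to a scalar and a regrouping of legs, the given projection is the partial swap
$$(u_1\otimes u_2)\otimes(v_1\otimes v_2)\longmapsto(u_1\otimes v_2)\otimes(v_1\otimes u_2).$$
Replace all $W_1$-edges and $W_2$-edges by $W$-edges, each carrying a dummy second factor. Replace the identification by the partial swap with its second input dangling, and treat its conjugate likewise. Put these extra legs in part $A$. The resulting old gate is $\psi$ times identity matrices on the dummy factors. Their product is a triangle, so Lemma 3.4(i) applies. ∎

## 5 When a Weak Interaction Appears

### 5.1 Inserting a Local Matrix

In this subsection, $\Theta$ is a PSD operator on $\mathrm{End}(\mathbb C^d)$ that preserves Hermitian matrices and fixes $I$. We assume that the eigenvalue $1$ is simple and that the other eigenvalues lie in $[0,1)$. We also assume that the largest of them, $\lambda$, is positive.

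Complete $I$ to a Hermitian eigenbasis with matrices $X_i$, where $\mathrm{tr}(X_iX_j)=d\,\delta_{ij}$ and $\mathrm{tr}X_i=0$. Regrouping the legs of $d\,\Theta^k$ gives an operator on two wires:
$$g_k=I\otimes I+\sum_i\lambda_i^k\,X_i\otimes X_i\qquad(k\ge1).$$
Let $X_1,\dots,X_r$ be the eigenvectors with eigenvalue $\lambda$. Put
$$H=\sum_{i\le r}X_i\otimes X_i,\qquad Y(y)=\sum_{i\le r}y_iX_i .$$

A *diagram* $\Omega$ is a closed network of operators $g_k$ with marked points on its wires. Let $f_\Omega(y)$ be its value when $\exp Y(y)$ is inserted at every mark. Let $f_{\Omega,j}$ be the homogeneous part of $f_\Omega$ of degree $j$.

**Lemma 5.1.** *For diagrams over a fixed finite set of operators $g_k$, the polynomial $f_{\Omega,j}$ is computable in time polynomial in $|\Omega|$ and $j$, with an oracle for $\mathrm{Holant}(\Theta)$.*

*Proof.* For polynomials in $y$, put $[p,p']=(p(\partial)p')(0)$.

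*Step 1: we can compute $[f_{\Omega,j},f_{\Omega',j}]$ for any two diagrams.*

Replace every mark by $N$ consecutive positions. Join each position of $\Omega$ to each position of $\Omega'$ by a copy of $g_k$. At a single position, arrange these copies according to a fixed linear order of the partner positions.

Expand every new copy of $g_k$. The value is $\sum_\mu c_\mu(N)\mu^k$, where $\mu$ ranges over polynomially many products of nonzero eigenvalues. Varying $k$ and solving a Vandermonde system gives $c_{\lambda^j}(N)$.

A term of $c_{\lambda^j}(N)$ chooses a non-identity summand in at most $j$ copies. If it does so in exactly $j$ copies, then all the summands come from $H$. Deleting the unused positions leaves a pattern whose value does not depend on $N$. A pattern using $b_t$ positions at each mark $t$ occurs $\prod_t\binom N{b_t}$ times. Hence $c_{\lambda^j}(N)$ is a polynomial in $N$ of degree at most $2j$, which we interpolate.

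The coefficient of $N^{2j}$ comes from $j$ copies with $2j$ distinct ends, and the binomials contribute $\prod_t1/b_t!$. These are the coefficients of the exponential series. Expanding that series gives
$$f_{\Omega,j}=\sum S_{i_1\dots i_j}\,y_{i_1}\cdots y_{i_j},$$
where the indices follow the order of the insertions. Define $S'$ from $\Omega'$ in the same way. The coefficient of $N^{2j}$ is then
$$\sum_{\pi\in \mathrm{Sym}(j)}\ \sum_{i_1,\dots,i_j}S_{i_1\dots i_j}\,S'_{i_{\pi(1)}\dots i_{\pi(j)}}=[f_{\Omega,j},f_{\Omega',j}].$$

*Step 2: a finitely generated algebra.*

Let $p_\Omega(y)$ be the value of $\Omega$ with $Y(y)$ at every mark. Let $\mathcal R$ be the span of all $p_\Omega$. It is a graded algebra, and it contains every $f_{\Omega,j}$. It is closed under conjugation of coefficients, because all the $X_i$ are Hermitian and we may reverse the wires.

The polynomial $p_\Omega(\partial)p_{\Omega'}$ is a sum of networks in which marks are joined by $H$. Since $H$ is a linear combination of finitely many $g_k$, we have $p(\partial)\mathcal R\subseteq\mathcal R$ for all $p\in\mathcal R$.

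We now use Hilbert's argument for rings of invariants. The Hermitian form $[\overline p,p']$ is positive definite, and the adjoint of multiplication by $p$ is $\overline p(\partial)$. So $\mathcal R^\perp$ is an $\mathcal R$-module, and the orthogonal projection onto $\mathcal R$ is $\mathcal R$-linear.

Choose finitely many $p_i=p_{\Omega_i}$ of positive degree that generate the same ideal of $\mathbb C[y]$ as all homogeneous elements of $\mathcal R$ of positive degree. Write such an element as $\sum h_ip_i$ and project the $h_i$ onto $\mathcal R$. Induction on the degree shows that $\mathcal R=\mathbb C[p_1,\dots,p_b]$.

*Step 3: recovering the polynomial.*

Let $\phi_i$ be the value of $\Omega_i$ with $\exp Y(y)-I$ at every mark. It is a fixed linear combination of functions $f_{\Omega'}$, and its lowest-degree part is $p_i$. Thus a monomial $\prod p_i^{n_i}$ of degree $j$ is the degree-$j$ part of $\prod\phi_i^{n_i}$.

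The latter product expands into polynomially many functions $f_{\Omega'}$, each a disjoint union of at most $j$ fixed diagrams. Step 1 therefore computes the pairing of $f_{\Omega,j}$ with every such monomial. These monomials span the degree-$j$ part of $\mathcal R$, on which the pairing is nondegenerate. A linear system of polynomial size now determines $f_{\Omega,j}$. ∎

**Lemma 5.2.** *$\mathrm{Holant}(\Theta)$ is #P-hard.*

*Proof.* Choose a real vector $y^*$ for which $Y=Y(y^*)$ has as many distinct eigenvalues as possible. This is an open condition, so we may take $y^*$ rational. Write $Y=\sum_{a=1}^p\theta_aQ_a$ with spectral projections $Q_a$. We have $p\ge2$, since $X_1$ is nonzero and traceless.

For $i\le r$, the compression $Q_aX_iQ_a$ is a scalar multiple $\xi_{a,i}Q_a$. Otherwise first-order perturbation would split the eigenvalue $\theta_a$ in $Y+\varepsilon X_i$. The vectors $\xi_a\in\mathbb R^r$ are distinct, because $\xi_a\cdot y^*=\theta_a$.

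Take a rational approximation $\theta'$ of $\theta$ with distinct entries, and put $\Lambda=\sum_a2^{\theta'_a}Q_a$. We first simulate $\Lambda$. For a diagram with $m$ marks,
$$f_\Omega(sy^*)=\sum_\omega c_\omega e^{s\omega},$$
where $\omega$ ranges over the polynomially many sums of $m$ eigenvalues of $Y$. Lemma 5.1 gives the moments $\sum_\omega c_\omega\omega^j=j!\,f_{\Omega,j}(y^*)$, and hence all $c_\omega$. Each $\omega=\sum n_a\theta_a$ determines $\omega'=\sum n_a\theta'_a$. The value with $\Lambda$ at every mark is $\sum_\omega c_\omega2^{\omega'}$. Thus we may use $\Lambda$ together with any finitely many $g_k$.

For $k\ge k_0$, the operator $g_k$ is positive definite. Let $\Gamma_n$ be the Zariski closure of the group generated by $\Lambda\otimes I$, $I\otimes\Lambda$ and $g_{k_0},\dots,g_n$. The Lie algebras of these groups increase with $n$. Fix $n$ at which they have stabilized, and call the resulting Lie algebra $\mathfrak g$.

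It contains $\log g_k$ for every $k\ge k_0$. So it contains $H=\lim_k\lambda^{-k}\log g_k$. It is also invariant under conjugation by $\Lambda\otimes I$ and $I\otimes\Lambda$. Projecting onto their common fixed space shows that $\mathfrak g$ contains
$$H_0=\sum_{a,b}(Q_a\otimes Q_b)H(Q_a\otimes Q_b)=\sum_{a,b}h_{ab}\,Q_a\otimes Q_b,\qquad h_{ab}=\xi_a\cdot\xi_b .$$
Here $h_{11}+h_{22}-2h_{12}=|\xi_1-\xi_2|^2>0$. Take a rational approximation $h'$ of $h$ with the same strict inequality. It is symmetric, and
$$\gamma=\sum_{a,b}2^{h'_{ab}}\,Q_a\otimes Q_b$$
lies in the closure of $\{\exp(sH_0)\}\subseteq\Gamma_n$. By Lemma 2.3 we may use $\gamma$.

Given a graph, take one closed wire for each vertex and one copy of $\gamma$ for each edge. In an eigenbasis of $Y$, the value is the partition function of a positive symmetric $d\times d$ matrix with entries $2^{h'_{ab}}$. Theorem 2.1 applies. ∎

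### 5.2 Hardness Proof

Call an operator $\Theta$ on $\mathrm{End}(U)$ a *channel* if it is completely positive, is PSD, and fixes $I$. Write $\Theta(X)=\sum_jL_jXL_j^*$. Self-adjointness gives $\sum L_j^*L_j=\sum L_jL_j^*=I$, and so
$$\sum_j\|L_jX-XL_j\|^2=2\langle X,X-\Theta(X)\rangle .$$
Hence the eigenvalues lie in $[0,1]$. The fixed space is the commutant of the $*$-algebra generated by the $L_j$.

**Lemma 5.3.** *From any tensor $\psi\in A\otimes B\otimes C$, gates and powers of PSD matrices produce a channel $\Theta$ with the following property: if $\Theta^2=\Theta$, then $K_BK_C=K_CK_B$.*

*Proof.* Restrict to the supports, and view $\rho_A^{-1/2}\psi$ as an isometry $J:\overline A\to B\otimes C$. Up to transposition, $\mathcal N_B=J^*\mathrm{End}(B)J$ and $\mathcal N_C=J^*\mathrm{End}(C)J$.

Put $\Phi(Y)=J^*YJ$ for $Y\in\mathrm{End}(B)$, and $\tau=\Phi^*(I)$. Composing with the Petz recovery map, define
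$$\Theta(X)=\Phi\big(\tau^{-1/2}\,\Phi^*(X)\,\tau^{-1/2}\big).$$
This is a channel with the same range as $\Phi$.

Suppose that it is idempotent. Then this range is its fixed algebra, which is spanned by projections. For such a projection $P$, the matrix $Y=\tau^{-1/2}\Phi^*(P)\tau^{-1/2}$ satisfies $0\le Y\le I$ and $J^*YJ=P$. Considering the range and the kernel of $P$ separately gives $YJ=JP$. For $Z\in\mathrm{End}(C)$, we conclude that $J^*ZJP=J^*ZYJ=PJ^*ZJ$. ∎

**Theorem 5.4.** *If $\mathcal F$ violates the Triangle condition, then $\mathrm{Holant}(\mathcal F)$ is #P-hard.*

*Proof.* By Lemmas 3.3, 5.3 and 2.3, we may use a channel $\Theta$ on $\mathrm{End}(U)$ with an eigenvalue in $(0,1)$.

Decompose $U=\bigoplus_{\alpha\in D}A_\alpha\otimes N_\alpha$ so that the fixed algebra is $\mathcal N=\bigoplus I\otimes\mathrm{End}(N_\alpha)$. Let $P_\alpha$ be the projections onto the summands. The $L_j$ act only on the factors $A_\alpha$. Hence $\Theta$ acts on the $(\alpha,\beta)$ block as $\Theta_{\alpha\beta}\otimes\mathrm{id}$. The eigenvalue $1$ is simple in each $\Theta_{\alpha\alpha}$, and does not occur in $\Theta_{\alpha\beta}$ for $\alpha\neq\beta$.

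Interpolation gives $\Pi_{\mathcal N}=\lim\Theta^k$. The column space of its Choi matrix gives $\Pi_{\mathcal N'}$. Their product is the projection onto $\mathrm{span}\{P_\alpha\}$. By Lemma 4.1, we may use variables ranging over $D$ that control the $P_\alpha$. There are two cases.

(1) *Some $\Theta_{\delta\delta}$ has an eigenvalue in $(0,1)$.* We first simulate the constant $e_\delta$. For a network using this constant, let $z(\alpha)$ be its value when all occurrences are replaced by $e_\alpha$. These functions span a subspace of $\mathbb C^D$. Fix networks whose functions $z_1,\dots,z_b$ span it.

Take an input network together with the conjugate of the $i$-th fixed network, and join all the constants to one variable. The oracle returns $\sum_\alpha z(\alpha)\overline{z_i(\alpha)}$. These inner products determine $z$, and hence $z(\delta)$.

We can now use $P_\delta$, and so $\Theta_{\delta\delta}\otimes\mathrm{id}$. In a closed network, the second factor contributes $\dim N_\delta$ for each of its loops. Dividing by this known factor simulates $\Theta_{\delta\delta}$. Lemma 5.2 gives hardness.

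(2) *Otherwise.* Some $\Theta_{\alpha\beta}$ with $\alpha\ne\beta$ is nonzero. Let $B_{ab}$ be the trace of the map $X\mapsto P_a\Theta^k(X)P_b$. This binary function is realizable, symmetric and non-negative. Its diagonal entries are at least $1$, while $0<B_{\alpha\beta}<1$ for large $k$. Theorem 2.1 gives hardness. ∎

## 6 The Algorithm

Assume that $\mathcal F$ satisfies the Triangle condition, and fix $\mathcal C$ as in Lemma 4.2. We count a sort and its conjugate as one.

Call a finite set $\mathcal L$ of sorts *easy* if the following holds for every integer $k$ and every number field $\mathbb K$. There is a polynomial-time algorithm for closed networks whose edges have sorts in $\mathcal L$ and whose vertices carry tensors of $\mathcal C$, of arity at most $k$, with entries in $\mathbb K$. These tensors are part of the input. We enlarge $\mathbb K$ when necessary, so that it is closed under conjugation and contains finitely many fixed constants.

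Call an orthogonal decomposition $W=\bigoplus_{\alpha\in D}W_\alpha$ *measurable* if $\Pi_\Delta\in\mathcal C$, where $\Delta=\mathrm{span}\{P_\alpha\}$. By Lemmas 4.1 and 4.2, the spaces $\Delta$ and $W_\alpha$ are then sorts. Moreover, $\mathcal C$ contains the equalities on $\Delta$, the control tensor and every $P_\alpha$. Consequently, Lemma 3.5 applies to every tensor $\sum_xe_x\otimes\psi(x)\in\mathcal C$ with $x\in D^n$.

### 6.1 Summing over Variables

Fix a measurable decomposition. The *relation* of a tensor whose legs all have sort $\Delta$ is the set of inputs on which it is nonzero.

**Lemma 6.1.** *There is a Mal'tsev operation on $D$ under which the relations of all such tensors in $\mathcal C$ are invariant.*

*Proof.* We follow the usual argument for #CSP (see [DR]). The relations are closed under conjunction, using equalities. They are closed under projection, by summing $|f|^2$. Applying Lemma 3.5 to $|f|^2$ shows that they are rectangular: if $(u,v),(u,v'),(u',v')$ belong to one of them, then so does $(u',v)$.

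The ternary operations preserving all these relations form a subset of $D^{D^3}$. It is defined by finitely many constraints, so it is itself one of the relations. For each operation, record its values on all triples $(a,a,b)$, and then its values on all triples $(a,b,b)$. The three projections give the patterns $(a,a)$, $(a,b)$ and $(b,b)$. Rectangularity gives the pattern $(b,a)$, which is a Mal'tsev operation. ∎

**Lemma 6.2.** *Let $R\subseteq D^n$ be invariant and given by a frame. Let $\tau$ be a map on $R$ with boundedly many values, whose kernel $\{(x,x'):\tau(x)=\tau(x')\}$ is invariant. In polynomial time, with an oracle for $\tau$, we can find a representative of every class. We can also compute a frame for every invariant union of classes, including each single class.*

*Proof.* The operation induces a Mal'tsev operation on the classes. Start from the classes met by the frame, and apply the operation to representatives until no new class appears. This finds all classes and the induced operation.

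Append $\tau$ as a last coordinate to the frame and to the representatives. Since this coordinate is determined by the others, the result is a frame for the graph of $\tau$. Extend the two operations to a Mal'tsev operation on the disjoint union of $D$ and the set of classes. Only finitely many such algebras occur. Use Theorem 2.2 to restrict the last coordinate, and then delete it. ∎

The elimination step in the next proof is the one of Cai and Chen [CC]. The difference is that our summand is a network with further edges, which is evaluated by a subroutine.

**Lemma 6.3.** *Suppose that $W=\bigoplus_{\alpha\in D}W_\alpha$ is measurable, and that $\mathcal L$ is easy and contains every $W_\alpha$. Then $\mathcal L\cup\{W\}$ is easy.*

*Proof.* Assign a variable $x_j\in D$ to each of the $n$ half-edges of sort $W$, and apply $P_{x_j}$ there. Start with the tensor product of all vertices, and contract the edges one at a time. Let $\psi_i(x)$ be the tensor after $i$ contractions. Then $\sum_xe_x\otimes\psi_i(x)\in\mathcal C$. Taking squared norms shows that
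$$R_i=\{x:\psi_i(x)\ne0\}$$
is invariant. The relation $R_0$ is a product of invariant relations of bounded arity, so we can compute its frame.

*From $R_i$ to $R_{i+1}$.* Let $a,b$ be the next two legs to be contracted. For $x\in R_i$, let $\tau(x)$ be the support of $\psi_i(x)$ on $\{a,b\}$. By Lemma 3.5, these subspaces are pairwise equal or orthogonal, so there are boundedly many. The kernel of $\tau$ is the relation of the function $\mathrm{tr}(\rho_{ab}(x)\rho_{ab}(x'))$, so it is invariant.

For given $x$, the marginal $\rho_{ab}(x)$ is a network over $\mathcal L$ with four dangling edges. Fix in advance finitely many tensors of $\mathcal C$ that span all tensors of $\mathcal C$ of this shape. Their inner products with $\rho_{ab}(x)$ are closed networks over $\mathcal L$, and they determine the marginal. Hence $\tau$ is computable in polynomial time.

The contraction vanishes exactly when $\tau(x)$ is orthogonal to the identity vector of the edge. So $R_{i+1}$ is a known union of classes, and Lemma 6.2 gives its frame.

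*Eliminating the variables.* After the last contraction we have a scalar function $F_n(x)$, a frame for its relation, and a polynomial-time algorithm for evaluating it. Define
$$F_{t-1}(x)=\sum_{c\in D}F_t(x,c).$$
Every $F_t$ belongs to $\mathcal C$, and $F_0$ is the required value. Suppose we have a frame and an evaluation algorithm for $F_t$.

Delete the last coordinate of the frame. On the resulting relation, let $\tau(x)$ be the line spanned by the row $F_t(x,\cdot)$. As before, these lines are pairwise equal or orthogonal, and the kernel is invariant. Lemma 6.2 gives a frame for each class. It also gives a frame for the union of the classes with nonzero row sum, which is the relation of $F_{t-1}$.

For each class, store a position $c$ at which its rows are nonzero, and the ratio $\kappa$ of the row sum to the entry at $c$. To evaluate $F_{t-1}(x)$, find the class of $x$ by membership tests and return $\kappa F_t(x,c)$. Return $0$ if there is no such class.

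An evaluation makes at most one recursive call per level, so it takes polynomial time. Each stored number is a ratio of two network values and has polynomial bit length. ∎

### 6.2 Atomic Sorts

Let $\psi\in\mathcal C$ have full support on a part $A$. The operators $K_B$ and $K_C$ are in $\mathcal C$. After regrouping their legs, they have column spaces $\mathcal N_B$ and $\mathcal N_C$. So $\Pi_{\mathcal N_B}$ and $\Pi_{\mathcal N_C}$ are in $\mathcal C$. By (3.1), their product shows that **the decomposition $A=\bigoplus_\alpha A_\alpha$ is measurable.**

Call a sort $W$ *atomic* if $\mathcal N_B\in\{\mathbb CI,\mathrm{End}(W)\}$ whenever $A$ is a full $W$-leg of a tensor in $\mathcal C$ and $B$ is a set of its other legs.

A tensor whose legs are all atomic need not be a product of binary tensors. The exceptional six-variable functions in [SC, GST] show the kind of obstruction that can occur. The next lemma handles this possibility by working with pairs of edges.

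**Lemma 6.4.** *Let $W$ be atomic and $\dim W\ge2$. Then at least one of the following holds.*

*(i) Whenever $\psi\in\mathcal C$ has a full $W$-leg, there is a single other leg $b$ with $\mathcal N_{\{b\}}=\mathrm{End}(W)$.*

*(ii) $\mathrm{End}(W)$ has a measurable decomposition into lines.*

*Proof.* Suppose that $\psi$ violates (i). The set of all other legs gives $\mathrm{End}(W)$, and the empty set gives $\mathbb CI$. Choose a minimal set $S$ with $\mathcal N_S=\mathrm{End}(W)$. Then $|S|\ge2$, so we may split $S$ into nonempty sets $B_1,B_2$. By minimality and atomicity, $\mathcal N_{B_1}=\mathcal N_{B_2}=\mathbb CI$.

Regard $K_S\in\mathcal C$ as a tensor with the three parts
$$\mathrm{End}(W),\qquad\mathrm{End}(B_1),\qquad\mathrm{End}(B_2).$$
It has full support on the first part. Its triangles give a measurable decomposition $\mathrm{End}(W)=\bigoplus_\alpha H_\alpha$, with $H_\alpha=H'_\alpha\otimes H''_\alpha$.

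Let $\iota$ denote the identity matrix viewed as a vector of $\mathrm{End}(W)$. Contracting the second part of $K_S$ with the identity gives $K_{B_2}$, which is $\iota$ times a nonzero tensor. Thus $\iota\iota^*$ lies in the first space of (3.2), taken for the tensor $K_S$. By symmetry it also lies in the second. Since it has rank one, it lies in a single block, and $\dim H'_\alpha=\dim H''_\alpha=1$ for that block. So one of the blocks is $\mathbb C\iota$.

Now consider the gate $(X,Z)\mapsto XZ^*$, with both inputs restricted to $H_\alpha$ by the same variable $\alpha$. Its support on the output is $\mathrm{span}\{XZ^*:X,Z\in H_\alpha\}$. This space is not orthogonal to $\iota$, since $\mathrm{tr}(XX^*)>0$ for $X\neq0$. For the block $\mathbb C\iota$, it equals $\mathbb C\iota$. By Lemma 3.5, it equals $\mathbb C\iota$ for every $\alpha$.

Hence every nonzero $X\in H_\alpha$ is a multiple of a unitary, and $XZ^*$ is scalar for all $Z\in H_\alpha$. This forces $Z$ to be a multiple of $X$. ∎

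### 6.3 Induction on the Dimension

**Theorem 6.5.** *Every finite set $\mathcal L$ of sorts is easy.*

*Proof.* Let $d$ be the largest dimension in $\mathcal L$, and call the sorts of dimension $d$ *large*. We use induction on $d$, and then on the number of large sorts. For $d=1$, the value is a product of scalars. For $d\ge2$, there are three cases.

**(1) Some large sort $W$ is not atomic.** Choose a tensor witnessing this, and consider (3.1).

If there are several summands, then $W$ has a measurable decomposition into smaller sorts. Replace $W$ by these sorts, and apply the induction hypothesis and Lemma 6.3.

If there is one summand, then Lemma 4.2(5) factors $W$ into two smaller sorts. Replace each $W$-edge by two parallel edges, and apply the induction hypothesis.

**(2) Some large sort $W$ satisfies Lemma 6.4(ii).** Remove $W$ from $\mathcal L$ and add the lines of the decomposition. The resulting set is easy by induction. By Lemma 6.3, it remains easy when we add the sort $\mathrm{End}(W)$. It suffices to redraw a network so that its $W$-edges occur in oppositely directed pairs.

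The *charge* of a vertex is its number of $W$-legs minus its number of $\overline W$-legs. Charges lie in $[-k,k]$ and sum to zero. List vertices so that each new charge has sign opposite to the current partial sum, stopping if that sum is zero. The partial sums stay in $[-k,k]$. So we find a nonempty set of at most $2k+1$ vertices with total charge zero. Removing it and repeating partitions the vertices into bounded groups of charge zero.

Within each group, pair the $W$-legs with the $\overline W$-legs, and call each pair a *slot*. The edges join the $W$-leg of slot $i$ to the $\overline W$-leg of slot $\pi(i)$, for some permutation $\pi$. Write $\pi=\pi_2\pi_1$ as a product of two involutions. Route the $i$-th edge through the group containing slot $\pi_1(i)$.

Each transposition of $\pi_1$ or $\pi_2$ now corresponds to two oppositely directed strands between the same two groups. Bundle them into one edge of sort $\mathrm{End}(W)$. Contract each group, together with the strands passing through it, to a single vertex. The new tensors belong to $\mathcal C$ and have bounded arity. The value is unchanged, and no $W$-edge remains.

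**(3) Every large sort is atomic and satisfies Lemma 6.4(i).** If a vertex tensor is zero, output $0$. Suppose that a vertex has a full large leg, and let $b$ be as in Lemma 6.4(i).

By (3.1), the tensor is a single triangle with $A'$ trivial and $\dim B'=d$. The leg $b$ has dimension at most $d$, so it equals $B'$. The tensor therefore splits as an invertible matrix on these two legs times a remaining tensor. Both factors are in $\mathcal C$ by Lemma 4.2(3), and linear algebra finds them.

Repeat this until no remaining tensor has a full large leg. The matrices split off form cycles and paths. Replace each cycle by its trace. Multiply the matrices along each path, and absorb the product into one end. Now no large leg is full.

For a large sort $W$, consider all proper subspaces $U$ with $\Pi_U\in\mathcal C$. Their projections form a bounded set. So we can fix finitely many of them, $U_1,\dots,U_s$, such that every $U$ in the family satisfies $\|\Pi_U-\Pi_{U_i}\|<1$ for some $i$. Let $J_i\in\mathcal C$ be the inclusion of the sort $U_i$. For this $i$, the dimensions of $U$ and $U_i$ agree and $J_i^*\Pi_UJ_i$ is invertible. The algorithm can find an index with these two properties by trying all $i$. Then
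$$G=\Pi_UJ_i\,(J_i^*\Pi_UJ_i)^{-1}$$
belongs to $\mathcal C$, and $GJ_i^*$ is the identity on $U$.

On each large edge, let $U$ be the support at its $W$-end, and insert $GJ_i^*$. This does not change the value. Make all these insertions simultaneously, using the supports computed before any insertion. Absorb $J_i^*$ into one end and $G$ into the other. The edge now has sort $U_i$.

All edges now have dimension less than $d$, and their sorts come from a fixed finite set. The bit length has grown only polynomially, so the induction hypothesis applies.

The depth of the induction depends only on $\mathcal C$ and $\mathcal L$. Hence the resulting algorithm runs in polynomial time. ∎

## 7 The Dichotomy

### 7.1 The Triangle Condition Determines the Complexity

**Theorem 7.1.** *Let $q\ge1$, and let $\mathcal F$ be a finite set of algebraic complex-valued functions on $[q]$ that is closed under conjugation. In particular, $\mathcal F$ may be any finite set of algebraic real-valued functions.*

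*If $\mathcal F$ satisfies the Triangle condition, then $\mathrm{Holant}(\mathcal F)$ is computable in polynomial time. Otherwise it is #P-hard under polynomial-time Turing reductions. Given $q$ and $\mathcal F$, it is decidable which case holds.*

*Proof.* Tractability is Theorem 6.5 with $\mathcal L=\{V\}$. Hardness is Theorem 5.4. Decidability is Lemma 7.3 below. ∎

### 7.2 Decidability

We express the condition through symmetries of a fixed tensor power. Automorphisms of powers were used to decide #CSP criteria in [DR, CCL]; see [LM] for complex weights. Here the symmetries are orthogonal matrices. We use the following theorem of Young, which builds on the invariant theory in [Sch].

**Theorem 7.2** ([Yo]). *Suppose two sets of real functions on the same domain are matched by an arity-preserving bijection, and corresponding closed networks always have the same value. Then a single real orthogonal matrix transforms each function into its partner.*

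**Lemma 7.3.** *The Triangle condition is decidable.*

*Proof.* For any square matrix $T$,
$$\|T-T^*\|^2=2\,\mathrm{tr}(TT^*)-2\,\mathrm{Re}\,\mathrm{tr}(T^2).$$
So $T$ is Hermitian exactly when $\mathrm{tr}(T^2)=\mathrm{tr}(TT^*)$.

Fix $j\in\{1,2\}$, and put $t=6$ if $j=1$ and $t=8$ if $j=2$. The number $\mathrm{tr}(T_j^2)$ is a contraction of $t$ copies of $\psi$ with $t$ copies of $\overline\psi$. Every leg in part $A$ is contracted according to the same pairing of the $2t$ copies. This pairing is an explicit $0$-$1$ vector $u_A\in V^{\otimes2t}$. Define $u_B,u_C$ likewise, and define $u'_A,u'_B,u'_C$ from $\mathrm{tr}(T_jT_j^*)$.

Regard $\widehat f=f^{\otimes t}\otimes\overline f^{\otimes t}$ as a function on the domain $[q]^{2t}$, of the same arity as $f$. Removing the unary vertices from a closed network over $\{\widehat f:f\in\mathcal F\}\cup\{u_A,u_B,u_C\}$ leaves a gate with a partition of its legs. Every partitioned gate arises this way. Hence $T_j$ is Hermitian for all gates if and only if replacing the three vectors $u$ by the three vectors $u'$ preserves the value of every closed network.

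The set of functions $\widehat f$ is closed under conjugation, so we may pass to real and imaginary parts. By Theorem 7.2, the last statement is equivalent to the existence of a real orthogonal matrix $O_j$ with
$$O_j^{\otimes\mathrm{arity}(f)}\widehat f=\widehat f\quad(f\in\mathcal F),\qquad O_ju_A=u'_A,\quad O_ju_B=u'_B,\quad O_ju_C=u'_C.$$
By Lemma 3.3, the Triangle condition holds exactly when both $O_1$ and $O_2$ exist. This is a sentence about real algebraic numbers, which is decidable by Tarski's theorem. ∎

## 8 Back to Non-negative Weights

A non-negative matrix is *block-rank-one* if any two of its rows are proportional or orthogonal. Lin and Wang call a set of non-negative functions *balanced* if every realizable function is block-rank-one for every division of its inputs into rows and columns. On the Boolean domain, they proved that balance is equivalent to their Block-rank-one condition and implies tractability [LW]. The latter implication holds on every domain.

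**Corollary 8.1.** *Every balanced finite set of non-negative algebraic functions on a finite domain satisfies the Triangle condition. Hence its Holant problem is in FP.*

*Proof.* A realizable PSD matrix $M$ is a direct sum of positive rank-one blocks and a zero block. So all real powers $M^s$ are non-negative and have the same zero pattern. The zero pattern of a gate using $M^s$ is then independent of $s$. Every $2\times2$ minor on four positive entries vanishes at positive integers $s$, and hence for all $s$. Thus adding $M^s$ preserves balance.

Let $\Theta$ be the channel of Lemma 5.3 for a realizable tensor. By the preceding paragraph, the Choi matrices of all $\Theta^s$ are block-rank-one with the same zero pattern. They are symmetric, and the one for $s=1$ is PSD. Hence all of them are PSD and have the same rank.

In particular, $\Theta^0$ is a channel, so the range $\mathcal S$ of $\Theta$ is a $*$-algebra. The common rank is $\dim\mathcal S'$. Let $\mathcal N\subseteq\mathcal S$ be the fixed algebra of $\Theta$. Rank cannot increase in the limit $\Theta^k\to\Pi_{\mathcal N}$, so $\dim\mathcal N'\le\dim\mathcal S'$. Since $\mathcal S'\subseteq\mathcal N'$, the commutants are equal, and $\mathcal N=\mathcal S$.

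Thus $\Theta$ is idempotent. Lemmas 5.3 and 3.3 finish the proof. ∎

The converse fails. The single binary function $\left[\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right]$ is not balanced, but all its gates are products of binary tensors and hence triangles. This is one of the tractable exceptions treated separately in [LW].

## 9 Conclusion

On every finite domain, the complexity of a real Holant problem is determined by how its gates connect three groups of inputs. The proof does not enumerate tractable families. On the Boolean domain, its criterion must agree with the explicit lists of [LW, SC, GST] unless every #P function is in FP; we have not rederived those lists.

Closure under conjugation is used throughout, since it makes marginals realizable and positive semidefinite. We leave open the classification of arbitrary complex function sets on domains of size at least three.
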